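\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wt}{wt}

\title{Goppa Codes Achieve List-Decoding Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goppa codes are among the oldest algebraic codes over small alphabets, and they underlie the McEliece cryptosystem. It has been known since the early 1970s that most irreducible Goppa codes meet the Gilbert--Varshamov bound. For list-decoding at constant rate, the best guarantee we know of is the Johnson bound applied to this distance.

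We prove that irreducible Goppa codes come within $\eps$ of list-decoding capacity with list size $O(1/\eps)$, in two settings. The first is any fixed alphabet, including the binary one, with a random support in a field of size $O_\eps(n)$. The second is any sufficiently large constant alphabet, with an \emph{arbitrary} support in a field of size at most $n^2$. This includes full-length codes, where the Goppa polynomial is the only random choice. Here the codes approach the generalized Singleton bound for each list size.

Both results come from theorems that transfer local properties from random linear codes to Goppa codes. For arbitrary supports, the main step is to construct one polynomial of small degree that is divisible by every Goppa polynomial whose code contains a given linear configuration.
\end{abstract}

\tableofcontents

\section{Introduction}

A code $C\subset\F_q^n$ is \emph{$(\rho,L)$ list-decodable} if every Hamming ball of relative radius $\rho$ contains at most $L$ codewords. The supremum of the rates at which this is possible with bounded $L$ is the \emph{list-decoding capacity} $1-h_q(\rho)$, where $h_q$ is the $q$-ary entropy function. Random linear codes achieve capacity with list size inversely proportional to the gap \cite{GHK11,LW21}. A long line of work asks which structured codes do the same; see \cite{Woo20}. We study this question for the classical codes of Goppa \cite{Gop70}.

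\begin{definition}[Irreducible Goppa Code]\label{def:goppa}
Let $q$ be a prime power and $Q=q^m$. A \emph{support} is a tuple $\alpha=(\alpha_1,\dots,\alpha_n)$ of distinct elements of $\F_Q$. For a monic irreducible $g\in\F_Q[x]$ of degree $t\ge2$, let
\[
\Gamma(\alpha,g)=\Bigl\{c\in\F_q^n:\ \sum_{i=1}^n\frac{c_i}{x-\alpha_i}\equiv0\pmod g\Bigr\}.
\]
This code is defined by $N=mt$ linear equations over $\F_q$, so its rate is at least the \emph{design rate} $R=1-N/n$. It has \emph{full length} if $n=Q$. A \emph{random Goppa polynomial} is a uniformly random monic irreducible polynomial of degree $t$ over $\F_Q$.
\end{definition}

Goppa showed that for most $g$ these codes meet the Gilbert--Varshamov bound: their relative distance is at least $\delta-o(1)$, where $\delta=h_q^{-1}(1-R)$ \cite{Gop71}; see also \cite[Chapter 12]{MS77}. The Johnson bound then gives bounded lists at every radius below
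\begin{equation}\label{eq:johnson}
\Bigl(1-\frac1q\Bigr)\Bigl(1-\sqrt{1-\frac{q\delta}{q-1}}\Bigr).
\end{equation}
Capacity corresponds to radius $\delta$ itself. For binary codes of rate $1/2$, the two radii are about $0.058$ and $0.110$. To our knowledge, no radius beyond \eqref{eq:johnson} has been established for these codes at constant rate. So the question is whether Goppa's theorem extends from distance to list-decoding.

This question also bears on how closely Goppa codes resemble random linear codes. The public key of the McEliece cryptosystem \cite{McE78} is a random binary irreducible Goppa code, and security arguments for it appeal to such a resemblance.

\subsection{Our Contributions}

We show that Goppa codes achieve capacity. Our first result applies to every alphabet.

\begin{theorem}[Informal; see Theorem~\ref{thm:ld-random}]\label{thm:intro-random}
Fix $q$, $\rho\in(0,1-1/q)$ and $\eps>0$. Suppose that $R\le1-h_q(\rho)-\eps$ and $Q\ge Kn$ for a suitable $K=2^{O_{q,\rho}(1/\eps)}$. With high probability over a random support and a random Goppa polynomial, $\Gamma(\alpha,g)$ is $(\rho,O_{q,\rho}(1/\eps))$ list-decodable. For $q=2$, the list size is at most $h_2(\rho)/\eps+3$.
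\end{theorem}

Our second result, which takes most of the work, needs no randomness in the support.

\begin{theorem}[Informal; see Theorem~\ref{thm:ld-all}]\label{thm:intro-all}
Fix $L\ge1$, $\eps>0$ and $q\ge q_1$, for a suitable $q_1=2^{O((L+\log(1/\eps))/\eps)}$. Let $n\le Q\le n^2$ and let $\alpha$ be \emph{any} support. With high probability over a random Goppa polynomial, $\Gamma(\alpha,g)$ is
\[
\Bigl(\frac{L}{L+1}(1-R-\eps),\,L\Bigr)\text{ list-decodable.}
\]
\end{theorem}

By the generalized Singleton bound \cite{ST23}, this radius is optimal for list size $L$, up to $\eps$. Taking $L=\lceil1/\eps\rceil$, full-length Goppa codes are list-decodable to radius $1-R-2\eps$ over alphabets of size $2^{O(1/\eps^2)}$. This matches the alphabet size obtained for random linear codes in \cite{AGGLZ25}.

Both theorems are special cases of more general statements. With a random support, Goppa codes inherit every local property of random linear codes (Theorem~\ref{thm:transfer}). With an arbitrary support, they avoid every coordinate-wise linear configuration at rates below its threshold for random linear codes (Corollary~\ref{cor:threshold}).

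\subsection{Techniques: From One Codeword to Several}

Goppa's argument takes two lines. A nonzero word $c$ lies in $\Gamma(\alpha,g)$ when $g$ divides a certain nonzero polynomial $F_c$ of degree less than $n$. This has probability at most $2nq^{-N}$, nearly as for a random linear code.

To treat list-decoding in the same way, we would want $r$ independent words to lie in the code with probability about $q^{-rN}$. But there are fewer than $q^N$ Goppa polynomials. For a fixed support, every possible event therefore has probability at least $q^{-N}$. This is an instance of the barrier to ``local similarity'' identified in \cite{MRSY24}. We get past it in two ways.

\medskip\noindent\textbf{Random Supports.}
When the support is random, the columns $(x-\alpha_i)^{-1}\bmod g$ of the parity-check matrix are nearly independent. Fourier analysis then bounds the probability for $r$ words by the $r$-th power of a single moment that depends only on $g$. That moment concerns just one rational function, so Goppa's argument bounds its average.

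\medskip\noindent\textbf{Arbitrary Supports.}
Over a large alphabet, we can afford to handle each pattern of agreements separately. The tuples of words with a given pattern form a linear space $E$ of $n\times r$ matrices. Following \cite{LMS25,GGSW26}, we sort these matrices by row span. Let $E_U$ consist of those whose rows lie in $U\subset\F_q^r$. We need to show that the code misses $E\setminus\{0\}$ when $\dim E_U\le(N-\eps n)\dim U$ for all $U$.

We first solve an easier problem, in which $g$ is replaced by many points of our own choosing in a small extension of $\F_Q$. We choose them one at a time, so that each imposes almost the largest possible number of conditions on the relevant spaces $E_U$. The outcome is certified by a nonzero determinant with one variable per point. We then replace these variables by well-separated Frobenius powers of a single variable. This gives a nonzero polynomial of degree at most $q^{N-\Omega(\eps n)}$ that every bad $g$ divides.

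\medskip\noindent\textbf{Independence of Frobenius Powers.}
The difficulty is in choosing the points. A space of pairs of polynomials such as $\{(F,F^q)\}$ can be large in every direction, and yet vanishing at a point imposes only half the expected number of conditions on it. Theorem~\ref{thm:frob} shows that no such relation holds on a large space of polynomials coming from words over $\F_q$. Its proof uses the fact that such a space is defined over $\F_q$, so that a family of parity checks has the same rank on it as each Frobenius conjugate of that family.

\subsection{Related Works}

\noindent\textbf{Goppa codes and Reed--Solomon codes.}
Binary Goppa codes can be list-decoded efficiently up to the Johnson radius of their \emph{designed} distance \cite{ABC10,BHNW13}. At constant design rate, this is an $O(1/\log n)$ fraction of errors. A Goppa code is a subfield subcode of a generalized Reed--Solomon code. Random Reed--Solomon codes achieve capacity \cite{AGGLZ25}, as do Reed--Solomon codes over prime fields \cite{BCPZZ26,Jer26}, while full-length ones in fixed characteristic need not \cite{Zhu26,AGG26}. These results do not reach our radii, because the ambient Reed--Solomon code has relative distance only $(t+1)/n=O(1/\log n)$. Algebraic geometry codes, sometimes called geometric Goppa codes, are a different family; see \cite{YZ26} for their local properties.

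\medskip\noindent\textbf{Structured ensembles and local properties.}
Binary ensembles known to achieve capacity include concatenated codes \cite{GR10}, LDPC codes \cite{MRRSW20}, random puncturings of low-bias codes \cite{GM22}, and the ensembles of \cite{MRSY24}. Transferring local properties from random linear codes is an idea of \cite{MRRSW20}, and Lemma~\ref{lem:light} is a version of their threshold theorem. Our Fourier argument is in the spirit of \cite{MRRSW20,GM22}. Choosing a random support amounts to shortening the full-length code at random, an operation whose effect on bias was studied in \cite{CCLM23}.

Local coordinate-wise linear (LCL) properties were introduced in \cite{LMS25}, which analyzes random Reed--Solomon codes by tracking dimensions as constraints are added. Lemma~\ref{lem:points} follows the same plan. We state Corollary~\ref{cor:threshold} in the row-span constrained form of \cite{GGSW26}, and its proof uses the quotient argument of these two papers. The partition used in Lemma~\ref{lem:pattern} is due to Chen and Zhang \cite{CZ25}. Bounding the number of bad places by the degree of a Wronskian or Moore determinant is familiar from subspace designs \cite{GK16,CDG26}. The passage from many variables to one is Kronecker's substitution.

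\subsection{Discussion and Open Problems}

Our results leave the following questions open.
\begin{itemize}
\item Do \emph{full-length binary} Goppa codes achieve capacity? Theorem~\ref{thm:intro-random} needs $Q/n$ to be at least a large constant, and Theorem~\ref{thm:intro-all} needs $q$ to be a large constant, so neither covers this case.
\item Our bounds are combinatorial. We do not give an efficient decoder for a constant fraction of errors.
\item Theorem~\ref{thm:intro-all} applies once $n$ is exponentially large in a power of $q$. What happens at shorter lengths?
\end{itemize}

\section{Preliminaries}

We write $\Delta$ for relative Hamming distance. A code is \emph{$(\rho,L)$ average-radius list-decodable} if $\frac1{L+1}\sum_{j=0}^L\Delta(c_j,y)>\rho$ for every word $y$ and all distinct codewords $c_0,\dots,c_L$. This implies $(\rho,L)$ list-decodability. A code \emph{contains} a matrix $M\in\F_q^{n\times r}$ if it contains every column of $M$.

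A \emph{random linear code with $N$ checks} is the kernel of a uniformly random matrix in $\F_q^{N\times n}$. It contains a given matrix of rank $k$ with probability $q^{-kN}$. At constant positive rate, its distribution is $o(1)$-close to that of a uniformly random subspace of dimension $n-N$.

\begin{theorem}[\cite{GHK11,LW21}]\label{thm:rlc}
For every $q$ and $\rho\in(0,1-1/q)$ there is a constant $C_{q,\rho}$ such that the following holds for each fixed $\eps\in(0,1-h_q(\rho))$. With probability $1-o(1)$, a random linear code with $\lceil(h_q(\rho)+\eps)n\rceil$ checks is $(\rho,C_{q,\rho}/\eps)$ list-decodable. For $q=2$, the list size may be taken to be $h_2(\rho)/\eps+2$.
\end{theorem}

\subsection{Goppa Codes}

Fix a support $\alpha$. For $M\in\F_q^{n\times r}$ with rows $M_1,\dots,M_n$, define
\[
\omega_M=\sum_{i=1}^n\frac{M_i}{x-\alpha_i}\in\F_Q(x)^r,
\qquad
F_M=\omega_M\prod_{i=1}^n(x-\alpha_i)\in\F_Q[x]^r.
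\]
The entries of $F_M$ have degree less than $n$. The map $M\mapsto F_M$ is $\F_q$-linear, and it is injective because $M_i$ is the residue of $\omega_M$ at $\alpha_i$. The code $\Gamma(\alpha,g)$ contains $M$ exactly when $g$ divides every entry of $F_M$.

\begin{lemma}\label{lem:divide}
A random Goppa polynomial divides a fixed nonzero $\Lambda\in\F_Q[x]$ with probability at most $2q^{-N}\deg\Lambda$. In particular, for $\delta\in(0,1-1/q)$, the code $\Gamma(\alpha,g)$ has a nonzero word of weight at most $\delta n$ with probability at most $2nq^{h_q(\delta)n-N}$.
\end{lemma}
\begin{proof}
There are at least $Q^t/(2t)=q^N/(2t)$ monic irreducible polynomials of degree $t$, and at most $(\deg\Lambda)/t$ of them divide $\Lambda$. For the second statement, apply this to $F_c$ for each of the at most $q^{h_q(\delta)n}$ words $c$ in question.
\end{proof}

\subsection{Notations and Conventions}

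We always assume $N\le n$. Asymptotic statements are for $n\to\infty$, with $q,r,L$ and the real parameters $\eps,\eta,\gamma,\delta,\rho$ fixed. They are uniform in $m$, $t$ and the support.

Let $\Omega$ be the algebraic closure of $\F_q$, and let $\sigma$ be its automorphism $z\mapsto z^q$. Powers of vectors are taken entrywise. For a finite-dimensional $\F_q$-space $E$, let $E^\vee$ be the $\Omega$-space of $\F_q$-linear maps $E\to\Omega$. It has dimension $\dim E$. Composition with $\sigma$ is a semilinear bijection of $E^\vee$, so it preserves the dimensions of subspaces.

We use two standard facts about Moore matrices.
\begin{itemize}
\item[(M1)] If the entries of $w\in\Omega^s$ are linearly independent over $\F_q$, then the vectors $\sigma^jw$, for any $s$ consecutive integers $j$, span $\Omega^s$.
\item[(M2)] If $y_1,\dots,y_e\in\F_{q^D}^s$ are linearly independent over $\F_q$, then the vectors $(y_l,y_l^q,\dots,y_l^{q^{D-1}})$ are linearly independent over $\Omega$.
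\end{itemize}
The second holds because every $\F_q$-linear map $\F_{q^D}\to\F_q$ is a linear combination of $\sigma^0,\dots,\sigma^{D-1}$.

\section{Independence of Frobenius Powers}

In this section the support is arbitrary and the Goppa polynomial plays no role.

\begin{definition}[Spread Space]
A subspace $E\subset\F_q^{n\times r}$ is \emph{$\gamma$-spread} if $\dim\{Mu:M\in E\}\ge\gamma n$ for every nonzero $u\in\F_q^r$.
\end{definition}

\begin{theorem}[Frobenius Independence]\label{thm:frob}
Fix $r\ge1$, $\gamma\in(0,1)$, an integer $\beta\ge300r^4/\gamma^2$, and $q\ge2\beta$. Let $n$ be sufficiently large and let $J\ge1$ satisfy $\beta^J\le\sqrt n$. If $E\subset\F_q^{n\times r}$ is $\gamma$-spread, then the vectors
\[
\bigl(F_M,\ F_M^{q},\ \dots,\ F_M^{q^{J-1}}\bigr),\qquad M\in E,
\]
span $\F_Q(x)^{rJ}$ over $\F_Q(x)$.
\end{theorem}

We keep these assumptions on $r,\gamma,\beta,q$ throughout the section. We first bound from below the rank of a family of parity checks on $E$. We then deduce a bound on the rank of Taylor coefficients, and use it to prove the theorem.

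\subsection{The Rank of Parity Checks}

Given a linear operator $Z$ and a subspace $Y$, write $\partial Y=\dim(Y+ZY)-\dim Y$. Clearly $\partial(Y+Y')\le\partial Y+\partial Y'$. Moreover, if $\mc T'$ is a $Z$-invariant subspace, then
\begin{equation}\label{eq:boundary}
\partial(Y\cap\mc T')\le\partial Y.
\end{equation}
Indeed, $Y'=Y\cap\mc T'$ satisfies $(Y'+ZY')\cap Y=Y'$, so $(Y'+ZY')/Y'$ embeds in $(Y+ZY)/Y$.

\begin{lemma}\label{lem:degrees}
Let $a_1,\dots,a_\nu\in\Omega$ be distinct, and let $1\le B\le k\le\nu$ be integers. Let $Z$ act on $\Omega^\nu$ by multiplying coordinate $i$ by $a_i^B$, and let $\mc P_k=\{(f(a_i))_i:f\in\Omega[x],\ \deg f<k\}$. Then every subspace $Y\subset\Omega^\nu$ satisfies
\[
\dim(Y+\mc P_k)-\dim Y\ \ge\ \frac{k}{4\nu}\Bigl(\codim Y-\frac{2\nu}{B}\,\partial Y\Bigr).
\]
\end{lemma}
\begin{proof}
Identify $\Omega^\nu$ with the polynomials of degree less than $\nu$. Call $e\in\{0,\dots,\nu-1\}$ \emph{present} if it is the degree of an element of $Y$, and \emph{missing} otherwise. There are $\codim Y$ missing degrees, and the left-hand side is the number of missing degrees below $k$.

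If $e$ is present and $e+B$ is missing, then $e+B$ occurs as a degree in $Y+ZY$ but not in $Y$. This happens for at most $\partial Y$ values of $e$. Hence, in all but at most $\partial Y$ residue classes modulo $B$, the missing degrees form an initial segment of the class.

Each class has at most $\lceil\nu/B\rceil\le2\nu/B$ elements, of which at least $\lfloor k/B\rfloor\ge k/(2B)$ are below $k$. So the exceptional classes contain at most $(2\nu/B)\,\partial Y$ missing degrees. In every other class, at least a $k/(4\nu)$ fraction of the missing degrees are below $k$.
\end{proof}

\begin{lemma}[Rank of Parity Checks]\label{lem:checks}
Fix $\delta>0$ and let $n$ be sufficiently large. Let $I\subset[n]$, $\delta n\le k\le|I|$ and $1\le s\le r$. For $i\in I$, let $w_i\in\Omega^s$ have entries that are linearly independent over $\F_q$. If $E\subset\F_q^{I\times s}$ has dimension at least $\gamma n/2$, then the maps
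\[
M\mapsto\sum_{i\in I}f(\alpha_i)\,w_i\cdot M_i,\qquad f\in\Omega[x],\ \deg f<k,
\]
span a subspace of $E^\vee$ of dimension at least $\gamma^2k/(128r^2)$.
\end{lemma}
\begin{proof}
Let $\mc T=(\Omega^s)^I$, and let $Z$ multiply block $i$ by $\alpha_i$. For $j\ge0$ define
\[
\mc T_j=\bigl\{(\lambda_i\,\sigma^{-j}w_i)_{i\in I}:\lambda\in\Omega^I\bigr\},
\qquad
H_j=\bigl\{(f(\sigma^{-j}\alpha_i)\,\sigma^{-j}w_i)_{i\in I}:\deg f<k\bigr\}\subset\mc T_j.
\]
The dot product gives a surjection $\mc T\to E^\vee$. It commutes with $\sigma$, because the matrices in $E$ have entries in $\F_q$. Since $H_j=\sigma^{-j}H_0$, the images of all the $H_j$ have the same dimension $\kappa$. This is the dimension we must bound. We will show that a few of the $H_j$ span most of $\mc T$.

Each $\mc T_j$ is $Z$-invariant. In the coordinates $\lambda$ on $\mc T_j$, we are in the setting of Lemma~\ref{lem:degrees}, with $\nu=|I|$, $a_i=\sigma^{-j}\alpha_i$, $B=q^j$ and $\mc P_k=H_j$. In particular $\partial H_j\le q^j$.

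Start with $Y=0$ and $e=0$. Suppose that $Y$ is a sum of spaces $H_j$ with $1\le j\le e$, so that $\partial Y\le2q^e$, and that $\codim Y>\gamma n/4$. By (M1), $\mc T_{e+1}+\dots+\mc T_{e+r}=\mc T$. So for some $j\in\{e+1,\dots,e+r\}$, the space $Y'=Y\cap\mc T_j$ has codimension at least $\gamma n/(4r)$ in $\mc T_j$. By \eqref{eq:boundary} and $q\ge32r/\gamma$,
\[
\frac{2\nu}{q^j}\,\partial Y'\le\frac{4n}{q}\le\frac{\gamma n}{8r}.
\]
Since $Y\cap H_j=Y'\cap H_j$, Lemma~\ref{lem:degrees} gives
\[
\dim(Y+H_j)-\dim Y=\dim(Y'+H_j)-\dim Y'\ge\frac{k}{4n}\cdot\frac{\gamma n}{8r}=\frac{\gamma k}{32r},
\]
provided that $q^j\le k$. Replace $Y$ by $Y+H_j$ and $e$ by $j$, and repeat.

As $\dim\mc T\le rn$, at most $S=32r^2n/(\gamma k)\le32r^2/(\gamma\delta)$ such steps can be made. Every index considered is thus at most $r(S+1)$, which is bounded independently of $n$. So the proviso $q^j\le k$ always holds for large $n$, and the process ends with $\codim Y\le\gamma n/4$. The image of $Y$ in $E^\vee$ then has dimension at least $\gamma n/2-\gamma n/4$. Hence $S\kappa\ge\gamma n/4$, which is the claim.
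\end{proof}

\subsection{The Rank of Taylor Coefficients}

Let $z\in\Omega$ lie outside the support, and let $A\in\Omega[[X]]^r$. Each coefficient of the power series $A(X)\cdot\omega_M(z+X)$ is $\F_q$-linear in $M$, so it defines an element of $E^\vee$. Put
\[
c=\frac{\gamma^2}{128r^3}.
\]

\begin{lemma}[Rank of Taylor Coefficients]\label{lem:taylor}
Let $n$ be sufficiently large, let $E\subset\F_q^{n\times r}$ be $\gamma$-spread, and let $1\le u\le\sqrt n$ be an integer. Then all but finitely many $z\in\Omega$ have the following property. For every $A\in\Omega[[X]]^r$ with $A(0)\ne0$, the first $u$ coefficients of $A(X)\cdot\omega_M(z+X)$ span a subspace of $E^\vee$ of dimension at least $cu$.
\end{lemma}
\begin{proof}
Suppose that infinitely many $z$ fail. Let $\delta_0=\gamma/(2rq^r)$. Choose $\lfloor\delta_0n/u\rfloor$ failing points $z$ outside the support, each with a series $A_z$ that witnesses the failure. The polynomial $G=\prod_z(x-z)^u$ has degree $\ell\in[\delta_0n/2,\delta_0n]$.

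By the Chinese remainder theorem, there is $A\in\Omega[x]^r$ with $A(z+X)\equiv A_z(X)\pmod{X^u}$ for each chosen $z$. Let $\mc W\subset E^\vee$ be spanned by the first $u$ Taylor coefficients of $A\cdot\omega_M$ at all chosen points. Then
\begin{equation}\label{eq:W}
\dim\mc W<c\ell.
\end{equation}

\medskip\noindent\emph{Finding parity checks in $\mc W$.}
Let $k=\lceil\ell/r\rceil$. For $b\in\Omega[x]$ of degree less than $\ell$, let $v\in\Omega[x]^r$ be the remainder of $bA$ modulo $G$. Asking that all entries of $v$ have degree at most $\ell-k$ imposes $r(k-1)<\ell$ linear conditions on $b$. Fix a nonzero solution $b$. Then $v\ne0$, because the vector $A$ vanishes at no root of $G$.

For $\deg f<k$, the rational function $f\,(v\cdot\omega_M)/G$ vanishes to order at least two at infinity. Its residues at finite points therefore sum to zero:
\begin{equation}\label{eq:residue}
\sum_{i=1}^nf(\alpha_i)\,\frac{v(\alpha_i)\cdot M_i}{G(\alpha_i)}
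=-\sum_z\operatorname{Res}_z\frac{f\,b\,(A\cdot\omega_M)}{G}.
\end{equation}
As a function of $M$, the right-hand side lies in $\mc W$. Hence so does the left-hand side.

\medskip\noindent\emph{Bounding their rank.}
Let $p=(p_1,\dots,p_s)$ be a basis of the $\F_q$-span of the entries of $v$. Write $v=Pp$ with $P\in\F_q^{r\times s}$ nonzero, so that $v(\alpha_i)\cdot M_i=p(\alpha_i)\cdot(MP)_i$. Let $I$ be the set of $i$ for which $p_1(\alpha_i),\dots,p_s(\alpha_i)$ are linearly independent over $\F_q$. Every nontrivial $\F_q$-combination of $p_1,\dots,p_s$ has at most $\ell$ roots, so $n-|I|\le q^r\ell\le\gamma n/(2r)$.

Since $E$ is $\gamma$-spread, $\{MP:M\in E\}$ has dimension at least $\gamma n$. Its subspace $E^*$ of matrices whose rows outside $I$ are zero has dimension at least $\gamma n-s(n-|I|)\ge\gamma n/2$. Also $\delta_0n/(2r)\le k\le n/2\le|I|$. Apply Lemma~\ref{lem:checks} to $E^*$, with $w_i=p(\alpha_i)/G(\alpha_i)$. It shows that the maps in \eqref{eq:residue}, even when restricted to $\{M\in E:MP\in E^*\}$, span a space of dimension at least $\gamma^2k/(128r^2)\ge c\ell$. This contradicts \eqref{eq:W}.
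\end{proof}

\subsection{Ruling Out Relations}

To prove the theorem, we expand a hypothetical relation at one point and single out one Frobenius power. In a suitable range of exponents, the lower powers contribute nothing and the higher powers contribute too few dimensions to cancel it.

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
Suppose that the vectors do not span. Then there are $A_0,\dots,A_{J-1}\in\F_Q[x]^r$, not all zero, such that
\begin{equation}\label{eq:relation}
\sum_{j=0}^{J-1}A_j\cdot\omega_M^{q^j}=0\qquad\text{for all }M\in E.
\end{equation}
Choose $z$ outside the support that has the property in Lemma~\ref{lem:taylor} for all $u\le\sqrt n$. Write $\omega_M(z+X)=\sum_{l\ge0}\lambda_l(M)X^l$ with $\lambda_l\in(E^\vee)^r$. Then
\[
\omega_M(z+X)^{q^j}=\sum_{l\ge0}\lambda_l(M)^{q^j}X^{lq^j}.
\]
Let $a_j$ be the least order of vanishing at $z$ of an entry of $A_j$, with $a_j=\infty$ if $A_j=0$. Put $u_j=\beta^{J-j}\le\sqrt n$ and $\tau_j=u_jq^j$. Since $q\ge2\beta$, we have $\tau_{j+1}\ge2\tau_j$.

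Fix $j$ minimizing $a_j+2\tau_j$. Consider the coefficients of $X^e$ in \eqref{eq:relation} for $e<a_j+\tau_j$.
\begin{itemize}
\item A term with index $i<j$ does not contribute, since $a_i\ge a_j+2\tau_j-2\tau_i\ge a_j+\tau_j$.
\item A term with index $i>j$ contributes only through the entries of $\lambda_l^{q^i}$ with $l<2u_i$. Indeed, for $l\ge2u_i$ we have $a_i+lq^i\ge a_i+2\tau_i\ge a_j+2\tau_j$.
\end{itemize}
So these coefficients of the remaining term $A_j\cdot\omega_M^{q^j}$ lie in a subspace of $E^\vee$ of dimension at most
\begin{equation}\label{eq:few}
2r\sum_{i>j}u_i\le\frac{2r\,u_j}{\beta-1}<cu_j.
\end{equation}

Now write $A_j(z+X)=X^{a_j}\sum_{e\ge0}b_eX^e$, where $b_0\ne0$, and define
\[
A(X)=\sum_{l\ge0}\sigma^{-j}(b_{lq^j})\,X^l.
\]
The coefficient of $X^{a_j+lq^j}$ in $A_j\cdot\omega_M^{q^j}$ is $\sum_{l'\le l}b_{(l-l')q^j}\cdot\lambda_{l'}(M)^{q^j}$. This is the image under $\sigma^j$ of the coefficient of $X^l$ in $A(X)\cdot\omega_M(z+X)$. As $A(0)\ne0$, Lemma~\ref{lem:taylor} shows that these coefficients, for $l<u_j$, span a space of dimension at least $cu_j$. Their exponents are below $a_j+\tau_j$, so this contradicts \eqref{eq:few}.
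\end{proof}

\section{Local Properties of Goppa Codes}

\subsection{Arbitrary Supports}

\begin{definition}[Density]
For subspaces $E\subset\F_q^{n\times r}$ and $U\subset\F_q^r$, let $E_U$ be the space of matrices in $E$ whose row span is contained in $U$. The \emph{density} of $E$ is
\[
\mu(E)=\max_{U\ne0}\frac{\dim E_U}{\dim U}.
\]
\end{definition}

A code with $N$ checks imposes at most $N\dim U$ conditions on $E_U$. So if $\mu(E)>N$, every such code contains a nonzero matrix of $E$. We show that Goppa codes nearly reach this limit. Given $r\ge1$ and $\eps\in(0,1)$, set
\begin{equation}\label{eq:params}
\gamma=\frac{\eps}{8r},\qquad
\beta=\Bigl\lceil\frac{300r^4}{\gamma^2}\Bigr\rceil,\qquad
d=2+\Bigl\lceil\frac{16}{\eps}\Bigr\rceil,\qquad
q_0(r,\eps)=\beta^{8d}.
\end{equation}
Note that $q_0(r,\eps)=(2r/\eps)^{O(1/\eps)}$, and that it increases with $r$.

\begin{theorem}[Subspace Avoidance]\label{thm:avoid}
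Fix $r\ge1$, $\eps\in(0,1)$ and $q\ge q_0(r,\eps)$. Let $n$ be sufficiently large, let $n\le Q\le n^2$, and let $\alpha$ be any support. If $E\subset\F_q^{n\times r}$ satisfies $\mu(E)\le N-\eps n$, then for a random Goppa polynomial $g$,
\[
\Prob\bigl(\Gamma(\alpha,g)\text{ contains a nonzero }M\in E\bigr)\le q^{-\eps n/3}.
\]
\end{theorem}

For the proof, put $D=dm$ and $J=(d-2)m$. Then $\F_Q\subset\F_{q^D}$ and $J=O(\log n)$. Also $\beta^J\le q^{m/8}\le n^{1/4}$. Thus Theorem~\ref{thm:frob} applies, with these $\gamma,\beta,J$, to matrices with at most $r$ columns. We begin with the version of the problem in which we choose the roots.

\begin{lemma}\label{lem:points}
Under the hypotheses of Theorem~\ref{thm:avoid}, there are $\theta_0,\dots,\theta_{T-1}\in\F_{q^D}$ with $TJ\le N-2\eps n/3$ such that $M\mapsto(F_M(\theta_0),\dots,F_M(\theta_{T-1}))$ is injective on $E$.
\end{lemma}
\begin{proof}
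For a subspace $E'\subset E$ and $\theta\in\F_{q^D}$, let $E'[\theta]=\{M\in E':F_M(\theta)=0\}$. We claim the following.
\begin{enumerate}
\item[(i)] If $\mu(E')\ge2\gamma n$, then some $\theta$ satisfies $\mu(E'[\theta])\le\mu(E')-J$.
\item[(ii)] In all cases, some $\theta$ satisfies $\dim E'[\theta]\le\max\{\dim E'-J,0\}$.
\end{enumerate}

For (i), write $\mu=\mu(E')$. Call $U$ \emph{critical} if $\dim E'_U>(\mu-J)\dim U$. Only critical subspaces need attention. Let $U$ be critical, of dimension $k$. Writing rows in a basis of $U$, we regard $E'_U$ as a subspace of $\F_q^{n\times k}$. This does not affect whether $F_M(\theta)=0$.

For nonzero $u\in\F_q^k$, the kernel of $M\mapsto Mu$ on $E'_U$ is $E'_W$ for a hyperplane $W$ of $U$. So the image has dimension more than
\[
(\mu-J)k-\mu(k-1)=\mu-Jk\ge\gamma n.
\]
Thus $E'_U$ is $\gamma$-spread. By Theorem~\ref{thm:frob}, it contains $kJ$ matrices $M$ whose vectors $(F_M,\dots,F_M^{q^{J-1}})$ have a nonzero determinant $\Lambda_U\in\F_Q[x]$. We have $\deg\Lambda_U\le rnq^J$.

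There are at most $q^{r^2}$ subspaces $U$, and $q^{r^2}rnq^J<Q^2q^J=q^D$ for large $n$. So some $\theta\in\F_{q^D}$ is a root of none of the $\Lambda_U$. For each critical $U$, the $kJ$ chosen vectors $F_M(\theta)$ are then linearly independent over $\F_q$, since a dependence over $\F_q$ would also hold among their $q^j$-th powers. Hence $\dim E'[\theta]_U\le\dim E'_U-kJ\le(\mu-J)k$. This proves (i).

For (ii), take a subspace of $E'$ of dimension $\min\{J,\dim E'\}$. For each nonzero $M$ in it, $F_M$ vanishes at fewer than $n$ points. Since $nq^J<q^D$, some $\theta$ makes $M\mapsto F_M(\theta)$ injective on this subspace. This proves (ii).

Starting from $E$, apply (i) as long as possible. This takes at most $\mu(E)/J$ steps and leaves a space of dimension less than $2r\gamma n=\eps n/4$. Then at most $\eps n/(4J)+1$ applications of (ii) reduce it to zero. In total, $TJ\le N-\eps n+\eps n/4+J\le N-2\eps n/3$ for large $n$.
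\end{proof}

We now pass from these points to a single irreducible polynomial.

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
We may assume $E\ne0$. Take $\theta_0,\dots,\theta_{T-1}$ from Lemma~\ref{lem:points}. Form a matrix over $\F_Q[x_0,\dots,x_{T-1}]$ with one row for each $M$ in a basis of $E$. That row is the concatenation of the vectors
\[
F_M(x_b)^{q^j},\qquad 0\le b<T,\quad0\le j<D.
\]
By Lemma~\ref{lem:points} and (M2), the rows are linearly independent at $x_b=\theta_b$. So some minor $\Lambda(x_0,\dots,x_{T-1})$ that uses all the rows is a nonzero polynomial.

Put $D'=(d+2)m$. The degree of $\Lambda$ in each variable is at most $rnq^D<q^{D'}$. Hence the substitution $x_b=x^{q^{bD'}}$ sends distinct monomials of $\Lambda$ to distinct monomials. It produces a nonzero $\Lambda^*\in\F_Q[x]$ of degree less than $q^{TD'}$. Since $q^{D'}$ is a power of $Q$, the same substitution sends $F_M(x_b)^{q^j}$ to $F_M(x)^{q^{j+bD'}}$.

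Suppose that $\Gamma(\alpha,g)$ contains a nonzero $M\in E$. Expand $M$ in our basis, and take the corresponding nontrivial $\F_q$-combination of the substituted rows. It consists of the vectors $F_M^{q^{j+bD'}}$, so it vanishes modulo $g$. Therefore $g$ divides $\Lambda^*$.

Finally, $D'/J=1+4/(d-2)\le1+\eps/4$ and $TJ\le n$, so $TD'\le TJ+\eps n/4\le N-5\eps n/12$. By Lemma~\ref{lem:divide}, $g$ divides $\Lambda^*$ with probability at most $2q^{-5\eps n/12}\le q^{-\eps n/3}$.
\end{proof}

We next express the theorem in the language of \cite{LMS25,GGSW26}. An \emph{$r$-local profile} is a tuple $\mathbf V=(V_1,\dots,V_n)$ of subspaces of $\F_q^r$. Let $E(\mathbf V)$ be the space of matrices with $M_i\in V_i$ for all $i$, and put
\[
v(U)=\dim E(\mathbf V)_U=\sum_{i=1}^n\dim(U\cap V_i).
\]
For $U\ne0$, a code \emph{contains $(\mathbf V,U)$} if it contains a matrix of $E(\mathbf V)$ with row span exactly $U$. Random linear codes begin to contain this pair at the rate
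\[
R_{\mathbf V}(U)=1-\frac1n\min_{W\subsetneq U}\frac{v(U)-v(W)}{\dim U-\dim W};
\]
see \cite[Section 3]{GGSW26}.

\begin{corollary}[Goppa Codes Below the Threshold]\label{cor:threshold}
Let $r,\eps,q,n,Q,\alpha$ be as in Theorem~\ref{thm:avoid}. Let $\mc F$ be a family of $r$-local pairs $(\mathbf V,U)$, each satisfying $R\le R_{\mathbf V}(U)-\eps$. Then $\Gamma(\alpha,g)$ contains a pair from $\mc F$ with probability at most $|\mc F|\,q^{-\eps n/3}$.
\end{corollary}
\begin{proof}
It suffices to treat one pair. Let $W$ attain the minimum in the definition of $R_{\mathbf V}(U)$, and call this minimum $\mu$. Then $\mu\le N-\eps n$. For $W\subset W'\subset U$, minimality gives $v(U)-v(W')\ge\mu(\dim U-\dim W')$. Subtracting this from the equality for $W$ gives
\[
v(W')-v(W)\le\mu\dim(W'/W).
\]
Let $V_i'$ be the image of $V_i\cap U$ in $U/W$. Then $\dim\bigl((W'/W)\cap V_i'\bigr)=\dim(W'\cap V_i)-\dim(W\cap V_i)$. So, in any basis of $U/W$, the profile $\mathbf V'$ satisfies $\mu(E(\mathbf V'))\le\mu$.

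If the code contains a matrix of $E(\mathbf V)$ with row span $U$, then reducing the rows modulo $W$ gives a nonzero matrix of $E(\mathbf V')$. Its columns are linear combinations of the original ones, so the code contains it. Now apply Theorem~\ref{thm:avoid}.
\end{proof}

\subsection{Random Supports}

We now allow any $q$. For a matrix $M$, let $\mc O(M)$ be its orbit under row permutations. An \emph{$r$-local family} is a union $\mc B\subset\F_q^{n\times r}$ of such orbits. A code \emph{avoids} $\mc B$ if it contains no matrix of $\mc B$.

\begin{theorem}[Transfer of Local Properties]\label{thm:transfer}
Fix $q$, $r\ge1$, $\eta\in(0,1)$ and $\delta\in(0,1-1/q)$. Suppose that
\[
Q\ge\max\{4q^{3r/\delta},\,6/\eta\}\cdot n
\qquad\text{and}\qquad
N\ge(h_q(\delta)+\eta)n.
\]
Let $\mc B$ be an $r$-local family that a random linear code with $N'\le N-\eta n$ checks avoids with probability at least $1/2$. Then, for a uniformly random support $\alpha$ and an independent random Goppa polynomial $g$, the probability that $\Gamma(\alpha,g)$ does not avoid $\mc B$ is exponentially small in $n$.
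\end{theorem}

We prove three lemmas under the hypotheses of the theorem. Put $K_0=4rq^{2r^2}$. Call an $n\times j$ matrix $M$ \emph{light} if $1\le j\le r$, it has rank $j$, and $|\mc O(M)|\le K_0q^{jN'}$. The first lemma is essentially from \cite{MRRSW20}. We include its short proof.

\begin{lemma}\label{lem:light}
Every linear code that contains a matrix of $\mc B$ contains a light matrix.
\end{lemma}
\begin{proof}
Take a matrix of $\mc B$, which is necessarily nonzero, and let $M$ consist of a maximal set of $k$ independent columns of it. It suffices to find a $k\times j$ matrix $A$ such that $MA$ is light. Suppose there is none. Let $Y$ count the members of $\mc O(M)$ contained in a random linear code with $N'$ checks, so that $\E Y=|\mc O(M)|q^{-kN'}$.

If the column spans of $M',M''\in\mc O(M)$ meet in dimension $j$, the code contains both with probability $q^{-(2k-j)N'}$. When $j\ge1$, we have $M'A'=M''A''$ for some $k\times j$ matrices $A',A''$ of rank $j$. For uniform $M''\in\mc O(M)$, the matrix $M''A''$ is uniform in $\mc O(MA'')$. Such pairs therefore form at most a $q^{2r^2}/(K_0q^{jN'})$ fraction of all pairs. Summing over $j$ gives
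\[
\frac{\operatorname{Var}Y}{(\E Y)^2}\le\frac{rq^{2r^2}}{K_0}=\frac14.
\]
So $Y>0$ with probability at least $3/4$. In that case the random linear code contains a matrix of $\mc B$, contrary to hypothesis.
\end{proof}

Fix $g$, identify $\F_Q[x]/(g)$ with $\F_q^N$, and let $\psi$ be a nontrivial additive character of $\F_q$. Put $w=\lfloor\delta n/(2r)\rfloor$, and define
\[
\varphi(\xi)=\E_{a\in\F_Q}\,\psi\bigl(\xi\cdot(x-a)^{-1}\bigr),
\qquad
S(g)=\sum_{\xi\in\F_q^N}|\varphi(\xi)|^{2w}.
\]

\begin{lemma}\label{lem:moment}
For sufficiently large $n$, we have $\E_gS(g)\le4w+1$.
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_{2w}$ be independent and uniform in $\F_Q$, and let
\[
\omega=\sum_{i\le w}\frac1{x-a_i}-\sum_{i>w}\frac1{x-a_i}.
\]
By orthogonality of characters, $S(g)=q^N\,\Prob(\omega\equiv0\bmod g)$.

If $\omega$ is the zero rational function, then each value among the $a_i$ occurs at least twice. So at least $w$ of the $a_i$ repeat an earlier value. Since $8w\le4n$ and $w\ge\delta n/(3r)$, this has probability at most
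\[
\binom{2w}{w}\Bigl(\frac{2w}{Q}\Bigr)^w\le\Bigl(\frac{8w}{Q}\Bigr)^w\le q^{-3rw/\delta}\le q^{-N}.
\]
Otherwise $\omega$ has a nonzero numerator of degree less than $2w$. By Lemma~\ref{lem:divide}, $g$ divides it with probability at most $4wq^{-N}$.
\end{proof}

\begin{lemma}\label{lem:contain}
Let $M\in\F_q^{n\times j}$ have rank $j\le r$. Suppose that every nonzero vector in its column span has weight more than $\delta n$. Then for every $g$,
\[
\Prob_\alpha\bigl(\Gamma(\alpha,g)\text{ contains }M\bigr)\le q^{\eta n/4}\,S(g)^j\,q^{-jN}.
\]
\end{lemma}
\begin{proof}
After any $\delta n$ or fewer rows of $M$ are deleted, the rest still span $\F_q^j$. As $2wj\le\delta n$, we can greedily find disjoint sets $B_1,\dots,B_{2w}\subset[n]$, each indexing a basis of $\F_q^j$.

First let the $\alpha_i$ be independent and uniform in $\F_Q$. The probability that $\omega_M\equiv0\pmod g$ is
\[
q^{-jN}\sum_{\xi_1,\dots,\xi_j}\ \prod_{i=1}^n\varphi\Bigl(\sum_lM_{il}\xi_l\Bigr)
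\ \le\
q^{-jN}\cdot\frac1{2w}\sum_{b=1}^{2w}\ \sum_{\xi_1,\dots,\xi_j}\ \prod_{i\in B_b}\Bigl|\varphi\Bigl(\sum_lM_{il}\xi_l\Bigr)\Bigr|^{2w},
\]
where we used $|\varphi|\le1$ and the AM--GM inequality. For each $b$, the map $(\xi_l)_l\mapsto(\sum_lM_{il}\xi_l)_{i\in B_b}$ is a bijection. So the right-hand side equals $q^{-jN}S(g)^j$.

The $\alpha_i$ are distinct with probability $\prod_{i<n}(1-i/Q)\ge e^{-n^2/Q}\ge q^{-\eta n/4}$. Conditioning on this event gives a uniformly random support, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By Lemma~\ref{lem:moment} and Markov's inequality, $S(g)\le q^{\eta n/(4r)}$ except with probability $(4w+1)q^{-\eta n/(4r)}$. For each $j\le r$, there are at most $(n+1)^{q^r}$ orbits of $n\times j$ matrices, and hence at most $(n+1)^{q^r}K_0q^{jN'}$ light ones. So for such $g$, the code contains a light matrix satisfying the weight condition of Lemma~\ref{lem:contain} with probability at most
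\[
\sum_{j=1}^r(n+1)^{q^r}K_0\,q^{j(N'-N)+\eta n/2}\le r(n+1)^{q^r}K_0\,q^{-\eta n/2}.
\]
If the code contains any other light matrix, it has a nonzero word of weight at most $\delta n$. By Lemma~\ref{lem:divide}, this has probability at most $2nq^{-\eta n}$. Outside these three events, the code avoids $\mc B$ by Lemma~\ref{lem:light}.
\end{proof}

\section{List-Decoding up to Capacity}

We now apply Theorems~\ref{thm:transfer} and~\ref{thm:avoid} to obtain the two results stated in the introduction.

\subsection{Random Supports over Every Alphabet}

\begin{theorem}[Capacity over Every Alphabet]\label{thm:ld-random}
Fix $q$, $\rho\in(0,1-1/q)$ and $\eps\in(0,1-h_q(\rho))$. There are $L=O_{q,\rho}(1/\eps)$ and $K=2^{O_{q,\rho}(1/\eps)}$ such that the following holds whenever $Q\ge Kn$ and $R\le1-h_q(\rho)-\eps$. For a uniformly random support and an independent random Goppa polynomial, $\Gamma(\alpha,g)$ is $(\rho,L)$ list-decodable, except with probability exponentially small in $n$. For $q=2$, one may take $L=\lfloor h_2(\rho)/\eps\rfloor+3$.
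\end{theorem}
\begin{proof}
Put $\eps'=\eps-\eps^2/2\ge\eps/2$ and $N'=\lceil(h_q(\rho)+\eps')n\rceil$. Note that $1/\eps'\le1/\eps+1$. By Theorem~\ref{thm:rlc}, a random linear code with $N'$ checks is $(\rho,L)$ list-decodable with probability $1-o(1)$, for $L$ as stated.

Let $\mc B$ consist of the $n\times(L+1)$ matrices whose columns are distinct and lie in a common ball of radius $\rho$. It is closed under row permutations, and avoiding it is the same as being $(\rho,L)$ list-decodable. Apply Theorem~\ref{thm:transfer} with $r=L+1$, $\delta=\rho$ and $\eta=\eps^2/4$. The condition $N'\le N-\eta n$ holds for large $n$.
\end{proof}

\subsection{Arbitrary Supports over Large Alphabets}

It remains to check that a violation of the generalized Singleton radius gives a space of small density. This is known \cite{LMS25,CZ25}; we give a proof in our notation.

\begin{lemma}\label{lem:pattern}
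Given $n,q,L,R$ and $\eps$, there is a collection of at most $2^{(L+1)(n+1)}$ spaces $E\subset\F_q^{n\times r}$, each with $r\le L$ and $\mu(E)\le(1-R-\eps)n$, that has the following property. Every linear code that is not $\bigl(\frac L{L+1}(1-R-\eps),L\bigr)$ average-radius list-decodable contains a nonzero matrix from one of these spaces.
\end{lemma}
\begin{proof}
Let $c_0,\dots,c_L$ be distinct codewords with $\sum_j\Delta(c_j,y)\le L(1-R-\eps)$. Put $I_i=\{j:c_{j,i}=y_i\}$ and $\kappa=(R+\eps)n$. For $S\subset\{0,\dots,L\}$, define
\[
\wt(S)=\sum_{i=1}^n\max\{|I_i\cap S|-1,\,0\}.
\]
Then $\wt(\{0,\dots,L\})\ge\sum_i|I_i|-n\ge L\kappa$. Let $S$ be minimal subject to $|S|\ge2$ and $\wt(S)\ge(|S|-1)\kappa$. Every nonempty proper subset $S'$ of $S$ has $\wt(S')\le(|S'|-1)\kappa$.

Relabel so that $S=\{0,\dots,r\}$. For $u=(u_1,\dots,u_r)\in\F_q^r$, set $u_0=0$. Let $V_i$ be the space of $u$ for which $u_j$ is constant over $j\in I_i\cap S$. The matrix with columns $c_1-c_0,\dots,c_r-c_0$ is nonzero, lies in $E(\mathbf V)$, and is contained in the code. The profile is determined by $S$ and $I_1,\dots,I_n$, which gives the bound on the number of spaces.

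To bound the density, let $U\subset\F_q^r$ have dimension $k\ge1$, and let $p_j$ be the functional $u\mapsto u_j$ on $U$. The codimension of $U\cap V_i$ in $U$ is the dimension of the affine hull of $\{p_j:j\in I_i\cap S\}$, taken to be zero if this set is empty.

The $p_j$ span the dual of $U$. Choose an ordered basis among them, and let $A_l$ be the span of its first $l$ elements. Set $A_{-1}=\emptyset$. The sets
\[
S_l=\{j\in S:p_j\in A_l\setminus A_{l-1}\},\qquad0\le l\le k,
\]
partition $S$ into $k+1$ nonempty parts. Points $p_j$ taken from different parts are affinely independent. So if $I_i$ meets $e_i$ parts, then $U\cap V_i$ has codimension at least $\max\{e_i-1,0\}$ in $U$. Summing over $i$,
\[
kn-\dim E(\mathbf V)_U\ \ge\ \wt(S)-\sum_{l=0}^k\wt(S_l)\ \ge\ (|S|-1)\kappa-(|S|-k-1)\kappa=k\kappa.
\]
Hence $\mu(E(\mathbf V))\le n-\kappa$, as required.
\end{proof}

\begin{theorem}[The Generalized Singleton Bound on Every Support]\label{thm:ld-all}
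Fix $L\ge1$, $\eps\in(0,1)$ and a prime power
\[
q\ge q_1=\max\bigl\{q_0(L,\eps),\ 2^{6(L+1)/\eps}\bigr\},
\]
where $q_0$ is given by \eqref{eq:params}. Let $n$ be sufficiently large, let $n\le Q\le n^2$, and let $\alpha$ be any support. With probability at least $1-2^{L+1}q^{-\eps n/6}$ over a random Goppa polynomial, $\Gamma(\alpha,g)$ is
\[
\Bigl(\frac L{L+1}(1-R-\eps),\,L\Bigr)\text{ average-radius list-decodable.}
\]
\end{theorem}
\begin{proof}
Since $(1-R-\eps)n=N-\eps n$, Theorem~\ref{thm:avoid} applies to each space in Lemma~\ref{lem:pattern}. By a union bound, the failure probability is at most $2^{(L+1)(n+1)}q^{-\eps n/3}\le2^{L+1}q^{-\eps n/6}$.
\end{proof}

\begin{thebibliography}{MRRSW20}
\small

\bibitem[ABC10]{ABC10} D.~Augot, M.~Barbier, and A.~Couvreur. List-decoding of binary Goppa codes up to the binary Johnson bound. arXiv:1012.3439, 2010.

\bibitem[AGG26]{AGG26} O.~Alrabiah, R.~Goyal, and V.~Guruswami. Combinatorial limitations of list-decoding Reed--Solomon codes. arXiv:2611.07607, 2026.

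\bibitem[AGGLZ25]{AGGLZ25} O.~Alrabiah, Z.~Guo, V.~Guruswami, R.~Li, and Z.~Zhang. Random Reed--Solomon codes achieve list-decoding capacity with linear-sized alphabets. \emph{Advances in Combinatorics}, 2025. arXiv:2304.09445.

\bibitem[BCPZZ26]{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005, 2026.

\bibitem[BHNW13]{BHNW13} P.~Beelen, T.~H{\o}holdt, J.~S.~R. Nielsen, and Y.~Wu. On rational-interpolation based list-decoding and list-decoding binary Goppa codes. \emph{IEEE Trans. Inform. Theory}, 2013. arXiv:1211.0122.

\bibitem[CCLM23]{CCLM23} X.~Chen, K.~Cheng, X.~Li, and S.~Mao. Random shortening of linear codes and applications. arXiv:2308.15746, 2023.

\bibitem[CDG26]{CDG26} G.~Cohen, D.~Doron, and N.~Goldgraber. Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers. arXiv:2609.32834, 2026.

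\bibitem[CZ25]{CZ25} Y.~Chen and Z.~Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.

\bibitem[GGSW26]{GGSW26} R.~Goyal, V.~Guruswami, Y.~Sun, and M.~Wootters. Locality of curve-decoding and improved proximity gaps. arXiv preprint, July 2026.

\bibitem[GHK11]{GHK11} V.~Guruswami, J.~H{\aa}stad, and S.~Kopparty. On the list-decodability of random linear codes. \emph{IEEE Trans. Inform. Theory}, 2011.

\bibitem[GK16]{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 2016.

\bibitem[GM22]{GM22} V.~Guruswami and J.~Mosheiff. Punctured low-bias codes behave like random linear codes. In \emph{FOCS}, 2022. arXiv:2109.11725.

\bibitem[Gop70]{Gop70} V.~D. Goppa. A new class of linear correcting codes. \emph{Problemy Peredachi Informatsii}, 6(3), 1970.

\bibitem[Gop71]{Gop71} V.~D. Goppa. A rational representation of codes and $(L,g)$-codes. \emph{Problemy Peredachi Informatsii}, 7(3), 1971.

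\bibitem[GR10]{GR10} V.~Guruswami and A.~Rudra. The existence of concatenated codes list-decodable up to the Hamming bound. \emph{IEEE Trans. Inform. Theory}, 2010.

\bibitem[Jer26]{Jer26} F.~G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870, 2026.

\bibitem[LMS25]{LMS25} M.~Levi, J.~Mosheiff, and N.~Shagrithaya. Random Reed--Solomon codes and random linear codes are locally equivalent. In \emph{FOCS}, 2025.

\bibitem[LW21]{LW21} R.~Li and M.~Wootters. Improved list-decodability of random linear binary codes. \emph{IEEE Trans. Inform. Theory}, 2021. arXiv:1801.07839.

\bibitem[McE78]{McE78} R.~J. McEliece. A public-key cryptosystem based on algebraic coding theory. \emph{DSN Progress Report} 42-44, 1978.

\bibitem[MRRSW20]{MRRSW20} J.~Mosheiff, N.~Resch, N.~Ron-Zewi, S.~Silas, and M.~Wootters. LDPC codes achieve list decoding capacity. In \emph{FOCS}, 2020.

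\bibitem[MRSY24]{MRSY24} J.~Mosheiff, N.~Resch, K.~Shang, and C.~Yuan. Randomness-efficient constructions of capacity-achieving list-decodable codes. arXiv:2402.11533, 2024.

\bibitem[MS77]{MS77} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.

\bibitem[ST23]{ST23} C.~Shangguan and I.~Tamo. Generalized Singleton bound and list-decoding Reed--Solomon codes beyond the Johnson radius. \emph{SIAM J. Comput.}, 2023.

\bibitem[Woo20]{Woo20} M.~Wootters. List-decodability of structured ensembles of codes. In \emph{MFCS}, 2020.

\bibitem[YZ26]{YZ26} C.~Yuan and R.~Zhu. Thresholds for local coordinate-wise linear properties of random one-point AG codes. arXiv:2610.12019, 2026.

\bibitem[Zhu26]{Zhu26} M.~Zhu. Superpolynomial lists for Reed--Solomon codes over binary extension fields. arXiv:2610.15815, 2026.

\end{thebibliography}

\end{document}
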